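\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}{Question}

\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title{Automorphisms of the Weyl division ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $0$. We show that the automorphism group of the quotient division ring of the first Weyl algebra over $k$ is generated by the inner automorphisms, the Fourier transform, the inversion $x\mapsto 1/x$, and the maps $\partial\mapsto\partial+r(x)$. This is a noncommutative analogue of the Noether--Castelnuovo theorem. More generally, we determine all isomorphisms between the quotient division rings of rings of differential operators on curves, and we decide when one of these division rings embeds in another.
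\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $0$ and all maps of algebras are $k$-linear. Given a smooth irreducible affine curve $X$ over $k$, the ring $\cD(X)$ of differential operators on $X$ is a noetherian domain of Gelfand-Kirillov dimension $2$. We write $Q(X)$ for its quotient division ring, which depends only on the function field $k(X)$. When $X=\mathbb A^1$, the ring $\cD(X)$ is the Weyl algebra $A_1$, with generators $x,\partial$ and relation $[\partial,x]=1$, and $Q(X)$ is the \emph{Weyl division ring} $D_1$.

These division rings form one of the families in Artin's proposed birational classification of noncommutative surfaces \cite{Ar}. Bell and Smoktunowicz \cite{BS} proved that the family accounts for every finitely generated non-PI domain of GK dimension less than $3$ that has a nonzero locally nilpotent derivation. They also asked about the maps between its members. Bell, Ingalls and Ramkumar \cite{BIR} showed that if $Q(X)$ embeds in $Q(Y)$ then the genus of $X$ is at most that of $Y$, as conjectured in \cite{BS}.

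A birational classification has two parts: one must find the function fields, and one must find the isomorphisms between them. For commutative rational surfaces the second part is the theorem of Noether and Castelnuovo, which gives generators for the automorphism group of $k(x,y)$. Dixmier \cite{Di} found generators for the automorphism group of $A_1$ in 1968. To our knowledge, no set of generators was known for the automorphism group of $D_1$. The corresponding problem for the quantum plane has been studied by Alev and Dumas \cite{AD} and by Artamonov and Cohn \cite{AC}.

Our main result solves this problem for $D_1$.

\begin{thm}\label{thm: main1}
The group of $k$-algebra automorphisms of $D_1$ is generated by the inner automorphisms together with the following maps:
\begin{enumerate}
\item $\tau_r:(x,\partial)\mapsto(x,\partial+r(x))$, for $r\in k(x)$;
\item $\cF:(x,\partial)\mapsto(\partial,-x)$;
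\item $\iota:(x,\partial)\mapsto(x^{-1},-x^2\partial)$.
\end{enumerate}
\end{thm}

Equivalently, any two elements with commutator $1$ that generate $D_1$ as a division algebra are obtained from $(\partial,x)$ by finitely many of these substitutions and one conjugation.

We call an isomorphism $Q(X)\to Q(Y)$ \emph{elementary} if it carries $k(X)$ onto $k(Y)$. Such a map comes from an isomorphism of function fields and a rational $1$-form (Lemma \ref{lem: cent}). In positive genus there is essentially nothing else.

\begin{thm}\label{thm: main2}
Let $X$ and $Y$ be smooth irreducible affine curves over $k$, not both rational. Then every isomorphism $Q(X)\to Q(Y)$ is an elementary isomorphism followed by an inner automorphism. In particular, if $X$ is not rational then
$$\operatorname{Out}(Q(X))\ \cong\ \bigl(\Omega^1_{k(X)/k}\big/\,d\log k(X)^*\bigr)\rtimes\operatorname{Aut}_k(k(X)).$$
\end{thm}

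We also answer Question 2 of \cite{BS}. This is much easier; it only requires adding a degree bound to the method of reduction modulo $p$ used in \cite{BIR}.

\begin{thm}\label{thm: main3}
The ring $\cD(X)$ embeds in $Q(Y)$ if and only if $k(X)$ embeds in $k(Y)$.
\end{thm}

The classical proof of the Noether--Castelnuovo theorem starts by resolving the base points of a birational map. No such resolution is available for an abstract automorphism of $D_1$, and $A_1$ has no points to blow up. We instead regard $Q(Y)$ as a bimodule over $\cD(Y)$ and $\cD(X)$ and take its socle. This turns out to be a holonomic module on $Y\times X$, and hence a family of connections on $Y$. The key step, Proposition \ref{prop: orth}, shows that there is no middle cohomology between two independent generic members of the family. This takes the place of the fact that two fibres of a ruling do not meet. It yields an inequality that allows us to lower the rank of the family.

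The idea of describing automorphisms of Weyl algebras by holonomic bimodules is due to Belov-Kanel and Kontsevich \cite{BK,Ko}. A duality formula for bimodules over division rings, related to the one we use, appears in \cite{LT}. Our rank reduction adapts the algorithm of Katz \cite{Ka} and Arinkin \cite{Ari} for rigid connections, which Rains \cite{Ra} has related to changes of ruling on noncommutative surfaces. Their theorem cannot simply be quoted, because our operations must be independent of the parameter of the family.

The paper is organized as follows. In \S2 we recall what we need about connections. In \S3 we construct and study the bimodule of an isomorphism. In \S4 we prove the three theorems, and \S5 contains some remarks and questions.

\section{Elementary isomorphisms and connections}

We are free to shrink our curves, so we always assume that $X$ has a nowhere vanishing vector field $\partial=\partial_X$. Then $\cD(X)=\cO(X)[\partial]$ is a simple hereditary noetherian domain \cite[Chapter 15]{McR}. We write $\bar X$ for the smooth completion of $X$. The division ring $Q(X)$ embeds in the ring $k(X)((\partial^{-1}))$ of formal pseudo-differential operators. Thus each nonzero element has an order and a leading term, and both are invariant under conjugation.

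\begin{lem}\label{lem: cent}
The subfield $k(X)$ is its own centralizer in $Q(X)$, and its normalizer in $Q(X)^*$ is $k(X)^*$. The automorphisms of $Q(X)$ that fix $k(X)$ pointwise are the twists $\partial\mapsto\partial+\omega(\partial)$ with $\omega\in\Omega^1_{k(X)/k}$.
\end{lem}
\begin{proof}
If $d$ has order $j\neq0$ and $f\in k(X)\setminus k$, then $[d,f]$ has order $j-1$ and so is nonzero. Hence a nonzero element of the centralizer has order $0$, and subtracting its leading term must leave $0$. An element that normalizes $k(X)$ centralizes it, since conjugation preserves leading terms. Finally, if $\phi$ fixes $k(X)$ pointwise then $\phi(\partial)-\partial$ centralizes $k(X)$.
\end{proof}

Now let $F$ be an algebraically closed field of characteristic $0$, and let $W$ be a connection of rank $n$ over $F((t))$. By the Levelt--Turrittin theorem \cite{Ma}, for some $r$ there is a basis of $W\otimes F((t^{1/r}))$ in which $t\partial_t$ has matrix
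\begin{equation}\label{eq: LT}
\Theta=\operatorname{diag}(q_1,\dots,q_n)+R,\qquad q_j\in t^{-1/r}F[t^{-1/r}].
\end{equation}
Here $R$ is a constant matrix commuting with the diagonal part, and no two eigenvalues of $R$ differ by a nonzero element of $\frac1r\mathbb Z$. The $q_j$ are the \emph{exponential factors} of $W$. They add under tensor products and change sign under duality. If $W$ is irreducible, then they are distinct and form a single Galois orbit over $F((t))$.

We write $\deg q$ for the order of the pole of $q$, with $\deg0=0$. We let $h(W)$ be the dimension of the space of horizontal sections; one has $h(W)=h(W^\vee)$. We put
$$\irr W=\sum_j\deg q_j,\qquad \delta(W)=n+\irr W-h(W),\qquad \sigma(W)=\sum_j\max(1,\deg q_j).$$
Then $\delta(W)\ge0$, with equality only when $W$ is trivial. Moreover $\delta(W)$ is at least the sum of the values of $\delta$ on the terms of any composition series, or on the quotients of any filtration.

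By a \emph{connection} $N$ on a smooth projective curve $C$ over $F$ we mean one over the function field of $C$. We write $N_a$ for its formal completion at $a\in C$, and we call $a$ \emph{singular} if $\delta(N_a)>0$. We use two standard formulas; see \cite{Ari,BE,Ma}.

First, let $N$ have rank $n$, let $C$ have genus $g$, and let $U$ be an affine open set on which $N$ has no poles. The Euler--Poincar\'e formula says that the rank of the natural map $H^1_c(U,N)\to H^1(U,N)$ in de Rham cohomology is
\begin{equation}\label{eq: EP}
\sum_{a\in C}\delta(N_a)+(2g-2)n+\dim H^0(N)+\dim H^0(N^\vee).
\end{equation}

Second, let $C=\mathbb P^1$. A simple $A_1$-module of generic rank $n>0$ is the minimal extension of an irreducible connection $N$. Its Fourier transform has generic rank
\begin{equation}\label{eq: FT}
\sum_{a\neq\infty}\delta(N_a)+\sigma(N_\infty)-n.
\end{equation}

For holonomic modules and their direct images, inverse images and duality we refer to \cite{HTT}.

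\section{The bimodule of an isomorphism}

In this section we fix an isomorphism $\phi:Q(X)\to Q(Y)$ and use it to identify both division rings with a single ring $D$. Thus $D$ contains
$$A=\cD(Y),\qquad B=\cD(X),\qquad K=k(Y),\qquad L=k(X),$$
and it is the quotient division ring of both $A$ and $B$. The anti-automorphism of $B$ that fixes functions and sends $\partial_X$ to $-\partial_X$ identifies $(A,B)$-bimodules with left $\cD(Y\times X)$-modules.

\begin{lem}\label{lem: hol}
Every finitely generated $(A,B)$-sub-bimodule of $D$ is holonomic. There is a simple sub-bimodule $P$ of $D$ that is contained in every nonzero sub-bimodule.
\end{lem}
\begin{proof}
Let $T\subseteq D$ be finitely generated, and give it a good filtration. Suppose that the support of $\operatorname{gr}T$ in $T^*Y\times T^*X$ has a component of dimension at least $3$. This component dominates one of the two factors, say $T^*Y$, with fibres of positive dimension. Then $\operatorname{gr}T$ contains infinitely many homogeneous elements that are linearly independent over $\cO(T^*Y)$. Their lifts are left linearly independent over $A$. This is impossible, because any two elements of $D$ are left linearly dependent over $A$. The other factor is treated in the same way, using $B$ on the right.

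Thus $T$ is holonomic and has finite length. The second assertion follows, since any two nonzero left $A$-submodules of $D$ have nonzero intersection.
\end{proof}

We call $P$ the \emph{bimodule of $\phi$}. If we shrink $X$ and $Y$, then $P$ is replaced by its localization. Consequently
$$N_\phi=\bar L(Y)\otimes_{\cO(Y\times X)}P$$
depends only on $\phi$. Here $\bar L$ is an algebraic closure of $L$, and $\partial_Y$ makes $N_\phi$ a connection on the curve $\bar Y_{\bar L}$. We write $n(\phi)$ for its rank.

\begin{lem}\label{lem: zero}
If $n(\phi)=0$, then $\phi$ is an elementary isomorphism followed by an inner automorphism.
\end{lem}
\begin{proof}
The hypothesis says that $KPL$ is a torsion module over the Dedekind domain $K\otimes_kL$. It therefore contains a simple submodule $E=KwL\cong(K\otimes L)/\mathfrak m$.

Choose $f\in L\setminus k$, and let $u\in K[f]\subseteq K\otimes L$ be the minimal polynomial of $f$ over $K$ in the residue field. Then $u\in\mathfrak m$. Since $f$ is nonconstant and the characteristic is $0$, the element $u'=(\partial_Y\otimes1)(u)$ is not in $\mathfrak m$. Viewing $u$ and $u'$ as operators on $D$, for $e\in E$ we have
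$$u^m(\partial_Y^me)=(-1)^m\,m!\,(u')^me,\qquad u^m(\partial_Y^je)=0\quad(j<m).$$
Hence the sum $\sum_j\partial_Y^jE$ is direct, and so $K[\partial_Y]\otimes_KE$ embeds in $D$. This forces $\dim_KE=1$. By symmetry $E$ has dimension one over $L$. Thus $Kw=wL$, so $wLw^{-1}=K$.
\end{proof}

\begin{lem}\label{lem: simple}
The $(A\otimes\bar L)$-module $P\otimes_{\cO(X)}\bar L$ is simple.
\end{lem}
\begin{proof}
The module $M=PL\subseteq D$ is the generic fibre of a holonomic module, so it has finite length over $A\otimes L$. Let $M_0$ be a simple submodule. Then $M_0$ is torsion-free over $A$, while $M/M_0$ is torsion. The map $M_0\to M/M_0$ induced by right multiplication by $\partial_X$ is $(A\otimes L)$-linear, and so it is zero. Hence $M_0$ is an $(A,B)$-bimodule. It therefore contains $P$, and $M_0=M$.

An endomorphism of $M$ extends to $D\otimes_AM=D$, where it is right multiplication by an element that centralizes $L$. By Lemma \ref{lem: cent}, the endomorphism ring of $M$ is $L$. Thus $M$ stays simple over $\bar L$.
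\end{proof}

We record three consequences of the definition and of Lemma \ref{lem: simple}.
\begin{enumerate}
\item[(a)] Extending the ground field does not change $n(\phi)$. Indeed, $P$ has endomorphism ring $k$ and so stays simple, and hence $N_\phi$ is replaced by its base change.
\item[(b)] Suppose that $Y=\mathbb A^1$ and that $\psi$ is an elementary automorphism of $D_1$. Then $N_{\psi\phi}$ is obtained from $N_\phi$ by a M\"obius transformation and a tensor product with a rank one connection. Every such operation defined over $k$ arises in this way.
\item[(c)] Suppose that $Y=\mathbb A^1$ and $n(\phi)>0$. Since $\cF$ preserves $A_1$, the bimodule of $\cF\phi$ is $\cF(P)$. Hence $N_\phi$ is irreducible, $N_{\cF\phi}$ is the generic part of the Fourier transform of its minimal extension, and $n(\cF\phi)$ is given by \eqref{eq: FT}.
\end{enumerate}

We next show that the local data of $N_\phi$ really vary with the point of $X$. At a point of $\bar Y(k)$ we always use a local parameter that lies in $K$.

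\begin{lem}\label{lem: move}
Suppose that $n(\phi)>0$. Then at least one of the following holds:
\begin{enumerate}
\item $N_\phi$ has a singular point that is not in $\bar Y(k)$;
\item at some point of $\bar Y(k)$, an exponential factor of $N_\phi$ has a coefficient that is not in $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that neither holds, and write $N=N_\phi$. The derivation $\partial_X$ extends to $\bar L$, and it acts on $N$ and on each $N_a$, commuting with $\partial_Y$. We claim that it preserves a lattice $\Lambda_a$ in each $N_a$.

If $a$ is not singular, take the lattice spanned by the horizontal sections. It is preserved, because $\partial_X$ preserves both the horizontal sections and the completed local ring at $a$.

If $a$ is singular, then $a\in\bar Y(k)$. Choose a basis as in \eqref{eq: LT}, and let $S=\sum_\nu S_\nu t^\nu$ be the matrix of $\partial_X$ in this basis. Since the $q_j$ are defined over $k$, the fact that the two operators commute gives
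$$t\partial_tS+[\Theta,S]=\partial_X(R).$$
Comparing leading terms shows that the blocks of $S$ joining distinct exponential factors vanish. In the remaining blocks we have $(\nu+\operatorname{ad}R)S_\nu=0$ for $\nu\ne0$, and so $S_\nu=0$. Thus $\partial_X$ preserves the $\bar L[[t^{1/r}]]$-span of the basis, and we intersect this span with $N_a$. The claim follows.

The lattices $\Lambda_a$ define a vector bundle $\mathcal E$ on $\bar Y_{\bar L}$. For $a_0\in\bar Y(k)$ and large $j$, the space $H^0(\mathcal E(ja_0))$ is a nonzero finite-dimensional $\bar L$-subspace of $N$ that is stable under $\partial_X$. The sum of its Galois conjugates descends to $L$. Hence $k(Y\times X)\otimes P$ has nonzero $B$-torsion. The $B$-torsion is a $\cD(Y\times X)$-submodule, so it meets $P$ nontrivially. This is impossible since $P\subseteq D$.
\end{proof}

Let $F$ be an algebraic closure of $k(X\times X)$. Let $k_1,k_2\subseteq F$ be the algebraic closures of the two copies of $L$, so that $k_1\cap k_2=k$. Let $N_1$ and $N_2$ be the corresponding base changes of $N_\phi$ to $\bar Y_F$. The next result is the heart of the proof.

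\begin{prop}\label{prop: orth}
Let $n=n(\phi)>0$, and let $g$ be the genus of $\bar Y$. Then
$$\sum_{a\in\bar Y(F)}\delta\bigl((N_1^\vee\otimes N_2)_a\bigr)\ \le\ (2-2g)n^2.$$
\end{prop}
\begin{proof}
For a holonomic $(A,B)$-bimodule $T$, consider the $(B,A)$-bimodule
$$T^\vee=\Ext^2_{A\otimes B^{\op}}(T,A\otimes B^{\op}).$$
This is the usual holonomic duality. It is exact, it preserves simplicity, and where $T$ is a connection it gives the dual connection. Flat base change gives an isomorphism of $(B,D)$-bimodules
\begin{equation}\label{eq: bc}
T^\vee\otimes_AD\ \cong\ \Ext^2_{D\otimes B^{\op}}(D\otimes_AT,\,D\otimes B^{\op}).
\end{equation}
In particular, if $T$ is torsion on the left, then $T^\vee$ is torsion on the right. All of this also applies with $B$ in place of $A$. The bimodule $B$ is the direct image of $\cO_X$ under the diagonal embedding, so $B^\vee\cong B$.

Since $D\otimes_AP\cong D\cong D\otimes_BB$, two applications of \eqref{eq: bc} give
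$$P^\vee\otimes_AD\cong B^\vee\otimes_BD\cong D.$$
Thus the simple $(B,A)$-bimodule $P^\vee$ embeds in $D$. It is torsion-free over the hereditary noetherian domain $A$, and hence flat. It follows that
$$J:=P^\vee\otimes^{\mathbf L}_AP=P^\vee\otimes_AP$$
embeds in $P^\vee\otimes_AD\cong D$ as a $(B,B)$-bimodule. Since $B$ is a simple ring, every nonzero $(B,B)$-sub-bimodule of $D$ contains $B$. So $J$ is torsion-free on both sides, it contains $B$, and $J/B$ is torsion on both sides.

We now compare $J$ with its compactly supported version. Let
$$\Delta:X\times Y\times X\to X\times Y\times Y\times X,\qquad p:X\times Y\times X\to X\times X$$
be the diagonal embedding and the projection, and put $\mathcal G=P^\vee\boxtimes P$. Then $J=p_*\Delta^!\mathcal G[1]$; in particular $J$ is holonomic. Put $J_!=p_!\Delta^*\mathcal G[-1]$. Duality interchanges $*$ and $!$, and it interchanges the two factors of $\mathcal G$. Hence $J_!\cong J^\vee$, and we have an exact sequence of $(B,B)$-bimodules
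$$0\to(J/B)^\vee\to J_!\to B\to0.$$
The first term is torsion on the right, while $J$ is torsion-free. Therefore \emph{every homomorphism $J_!\to J$ factors through $B$, and so vanishes away from the diagonal of $X\times X$.}

Since $\Delta$ is the embedding of a smooth hypersurface, there is a canonical morphism $\Delta^*\mathcal G[-1]\to\Delta^!\mathcal G[1]$, and it is an isomorphism wherever $\mathcal G$ is a connection. Together with $p_!\to p_*$, it gives a homomorphism $J_!\to J$. Let $Z\subseteq X\times Y\times X$ be a dense open set on which the pullbacks of $P^\vee$ and $P$ are both connections. Let $\mathcal T$ be their tensor product, and let $\pi=p|_Z$. Then the natural map $\pi_!\mathcal T\to\pi_*\mathcal T$ factors as
$$\pi_!\mathcal T\to J_!\to J\to\pi_*\mathcal T,$$
so it vanishes at the generic point of $X\times X$. After extending scalars to $F$, the map on degree zero cohomology at that point is
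$$H^1_c(U,N_1^\vee\otimes N_2)\to H^1(U,N_1^\vee\otimes N_2),$$
where $U$ is the geometric generic fibre of $\pi$. Thus the number \eqref{eq: EP} is zero for $N_1^\vee\otimes N_2$, and the inequality follows.
\end{proof}

\section{Factorization theorem}

In this section we prove Theorems \ref{thm: main1}, \ref{thm: main2} and \ref{thm: main3}. We start with a local estimate. It is a variant of the estimates of Arinkin \cite{Ari}, in which we keep track of when the inequality is strict.

Let $V$ and $W$ be connections over $F((t))$, with $V$ irreducible. We say that $V$ is \emph{foreign} to $W$ if they have no exponential factor in common.

\begin{lem}\label{lem: local}
Let $V$ be irreducible of rank $r$, let $W$ have rank $n>0$, and put $m=\delta(V^\vee\otimes W)/r$. Suppose that $r>1$ or that $V$ is foreign to $W$. Then there is a rank one connection $\ell_0$, whose exponential factor is a truncation of one of those of $V$, such that
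$$m\ \ge\ \min\bigl(2n,\ \sigma(\ell_0^\vee\otimes W)\bigr)\ \ge\ n.$$
The first inequality is strict if $V$ is foreign to $W$.
\end{lem}
\begin{proof}
Let $p_1,\dots,p_r$ and $q_1,\dots,q_n$ be the exponential factors of $V$ and $W$. Put $\varepsilon(q)=1$ if $q$ is one of the $p_i$, and $\varepsilon(q)=0$ otherwise. The number $h(V^\vee\otimes W)$ is at most the multiplicity of $V$ as a composition factor of $W$, which is at most $\frac1r\sum_j\varepsilon(q_j)$. Hence
$$m\ge\sum_{j=1}^nc(q_j),\qquad\text{where}\quad c(q)=1+\frac1r\sum_{i=1}^r\deg(q-p_i)-\frac{\varepsilon(q)}{r^2}.$$

If $r=1$, we take $\ell_0=V$. After tensoring with $\ell_0^\vee$ we have $p_1=0$ and all $q_j\neq0$. Then $c(q_j)=1+\deg q_j>\max(1,\deg q_j)$, as required.

Now suppose that $r>1$. Let $s=a/b$, in lowest terms, be the largest non-integral degree of a term of $p_1$. Then $b\geq2$ and $b$ divides $r$. Let $\ell_0$ have as its exponential factor the sum of the terms of $p_1$ of degree greater than $s$. After tensoring with $\ell_0^\vee$, each $p_i$ has degree $s$, and their leading terms take $b$ different values equally often. It is enough to show that
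$$c(q)\ge\max(1,\deg q)\quad\text{if }s<2,\qquad\qquad c(q)\ge2\quad\text{if }s>2,$$
with strict inequality when $\varepsilon(q)=0$.

If $\deg q\neq s$, then $c(q)=1+\max(s,\deg q)$ and this is clear. If $\deg q=s$, then $\deg(q-p_i)=s$ for at least $r-r/b$ values of $i$. Hence $c(q)\geq c_0$, with strict inequality when $\varepsilon(q)=0$, where
$$c_0=1+s-\frac{a+1}{b^2}.$$
We have $c_0\ge1$ because $ab\ge a+1$. If $s<2$, then $a+1\le2b\le b^2$, and so $c_0\ge s$. If $s>2$, then $a\ge2b+1$, and so
$$b^2(c_0-2)=a(b-1)-b^2-1\ge b^2-b-2\ge0.$$
This completes the proof.
\end{proof}

We can now lower the rank. We keep the notation $k_1,k_2,F,N_1,N_2$ of \S3, and we write $\phi_{k_1}$ for the extension of $\phi$ to the ground field $k_1$.

\begin{prop}\label{prop: red}
Suppose that $n=n(\phi)>0$. Then $Y$ is rational. Moreover, identifying $Q(Y)$ with $D_1$, there is a product $\psi$ of Fourier transforms and elementary automorphisms, defined over $k_1$, such that $n(\psi\phi_{k_1})<n$.
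\end{prop}
\begin{proof}
Put $d_a=\delta((N_1^\vee\otimes N_2)_a)$. The singular points and exponential factors of $N_i$ are defined over $k_i$, and $k_1\cap k_2=k$. So Lemma \ref{lem: move} shows that at least one of the following holds:
\begin{enumerate}
\item[(i)] there is a point at which $N_1$ is singular and $N_2$ is not;
\item[(ii)] at some $a\in\bar Y(k)$, both are singular and $(N_1)_a$ has a composition factor that is foreign to $(N_2)_a$.
\end{enumerate}
In either case some $d_a$ is positive. Proposition \ref{prop: orth} now gives $g=0$ and $\sum_ad_a\le2n^2$. We take $Y=\mathbb A^1$.

The field $F$ is an algebraic closure of $k_1(X)$, and $N_2$ is the connection attached to $\phi_{k_1}$. By (b) and (c) of \S3, it suffices to lower the rank of $N_2$ by Fourier transforms, M\"obius transformations and rank one twists, all defined over $k_1$. We shall build these from $N_1$.

For each point $a$ we choose an irreducible formal connection $V_a$, and we put
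$$m_a=\delta\bigl(V_a^\vee\otimes(N_2)_a\bigr)/\rk V_a.$$
If $N_1$ or $N_2$ is nonsingular at $a$, we take $V_a$ to be trivial. Otherwise we take $V_a$ to be a composition factor of $(N_1)_a$ that makes $m_a$ as small as possible. The nontrivial $V_a$ are finite in number and are defined over $k_1$. In all cases $d_a\ge nm_a$, and so $\sum_am_a\le2n$.

Suppose that equality holds. Then $d_a=nm_a$ for all $a$, which excludes (i). It also shows that at the point in (ii) every composition factor attains the minimum. We may therefore assume that one of the following holds:
\begin{enumerate}
\item[(I)] $\sum m_a<2n$, and some $V_a$ has rank greater than $1$;
\item[(II)] $\sum m_a=2n$, and for some $a\in\bar Y(k)$ the connection $V_a$ is foreign to $(N_2)_a$;
\item[(III)] $\sum m_a<2n$, and every $V_a$ has rank $1$.
\end{enumerate}

\emph{Cases {\rm(I)} and {\rm(II)}.} Move the distinguished point to $\infty$. By Lemma \ref{lem: local} we have $m_\infty\ge n$, and the inequality is strict in case (II). So $m_a<n$ for all finite $a$, and the same lemma shows that these $V_a$ have rank $1$. Let $\ell_0$ be the connection that the lemma provides at $\infty$, and put $\sigma=\sigma(\ell_0^\vee\otimes(N_2)_\infty)$. In case (I) we have $m_\infty<2n$, and so $\sigma\le m_\infty$. In case (II) we have $\min(2n,\sigma)<m_\infty\le2n$, and so $\sigma<m_\infty$. In both cases
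$$\sum_{a\ne\infty}m_a+\sigma<2n.$$

The principal parts of a rational $1$-form can be prescribed arbitrarily, apart from the residue at $\infty$. So there is a rank one connection $\ell$ on $\mathbb P^1_{k_1}$ with $\ell_a\cong V_a$ for all finite $a$ and with the same exponential factor as $\ell_0$ at $\infty$. By \eqref{eq: FT}, the Fourier transform of $\ell^\vee\otimes N_2$ has rank $\sum_{a\neq\infty}m_a+\sigma-n<n$.

\emph{Case {\rm(III)}.} Move to $\infty$ a $k_1$-point at which $N_1$ and $N_2$ are both nonsingular. Choose a rank one connection $\ell$ on $\mathbb P^1_{k_1}$ with $\ell_a\cong V_a$ for all finite $a$ and with at worst a regular singularity at $\infty$. Put $N=\ell^\vee\otimes N_2$. By \eqref{eq: FT}, its Fourier transform $\widehat N$ has rank
$$\widehat n=\sum_a m_a<2n.$$
Furthermore $N_\infty\cong E^{\oplus n}$, where $E=x^\beta F((x^{-1}))$ for some $\beta\in k_1$.

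If $\beta\in\mathbb Z$, then $\sum_a\delta(N_a)<2n$. Since the number \eqref{eq: EP} is nonnegative, $N$ or $N^\vee$ has a nonzero horizontal section. As $N$ is irreducible, it is trivial, and so $\widehat n=0<n$.

Suppose that $\beta\notin\mathbb Z$. The minimal extension of $N$ has $n$ linearly independent $A_1$-homomorphisms to $E$. The Fourier transform of the $A_1$-module $E$ is $x^{-\beta}F((x))$. To see this, note that $\cF$ replaces $x\partial$ by $-x\partial-1$, and that $x$ and $\partial$ are bijections between consecutive eigenspaces of $x\partial$. Hence $\widehat N_0$ has $n$ linearly independent horizontal maps to $x^{-\beta}F((x))$. Put $N'=x^\beta\otimes\widehat N$. Since $\beta\notin\mathbb Z$, we obtain
$$h(N'_0)\ge n,\qquad h(\widehat N_0)\le\widehat n-n.$$
The expressions \eqref{eq: FT} for $\widehat N$ and $N'$ differ only in these two terms, and the Fourier transform of $\widehat N$ has rank $n$. So the Fourier transform of $N'$ has rank
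$$n+h(\widehat N_0)-h(N'_0)\ \le\ \widehat n-n\ <\ n.$$
The result follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: main1} and \ref{thm: main2}]
We begin with Theorem \ref{thm: main2}. Replacing $\phi$ by its inverse if necessary, we may assume that $Y$ is not rational. Then $n(\phi)=0$ by Proposition \ref{prop: red}, and Lemma \ref{lem: zero} gives the first assertion.

By Lemma \ref{lem: cent}, the elementary automorphisms of $Q(X)$ form the group $\Omega^1_{k(X)/k}\rtimes\operatorname{Aut}_k(k(X))$. The inner ones among them are the conjugations by elements of $k(X)^*$, which are the twists by logarithmic derivatives. This gives the formula for $\operatorname{Out}(Q(X))$.

For Theorem \ref{thm: main1}, let $G(k)$ be the group generated by the $\tau_r$, $\cF$ and $\iota$. It contains the translations $x\mapsto x+c$, since these are conjugate under $\cF$ to maps $\tau_r$ with $r$ constant. The translations and $x\mapsto x^{-1}$ generate ${\rm PGL}_2(k)$. So Lemma \ref{lem: cent} shows that $G(k)$ contains every elementary automorphism.

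Let $\phi$ be an automorphism of $D_1$. We apply Proposition \ref{prop: red} at most $n(\phi)$ times, and then we apply Lemma \ref{lem: zero}. This produces an algebraically closed field $k'\supseteq k$, an element $\psi\in G(k')$, and a nonzero $w$ in the Weyl division ring over $k'$ such that
$$\phi(x)=w\psi(x)w^{-1},\qquad\phi(\partial)=w\psi(\partial)w^{-1}.$$

It remains to descend to $k$. Write $\psi$ as a word in the generators and $w$ as a fraction. The two equations become identities between rational expressions in $x$ and $\partial$, involving finitely many coefficients and finitely many inversions. There are therefore a finitely generated $k$-subalgebra $R\subseteq k'$ and a nonzero $f\in R[x]$ such that the expressions can be evaluated in $R[x,f^{-1}]((\partial^{-1}))$, with every inverted element having a unit as its leading coefficient. Choose a $k$-algebra homomorphism $R\to k$ that does not annihilate $f$. It carries the generators occurring in $\psi$ to generators of $G(k)$, it carries $w$ to a nonzero element of $D_1$, and it preserves both identities. This completes the proof.
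\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main3}]
If $k(X)\subseteq k(Y)$, then derivations of $k(X)$ extend to $k(Y)$, and so $\cD(X)$ embeds in $Q(Y)$.

Conversely, let $\phi:\cD(X)\to Q(Y)$ be an embedding. We may assume that $X$ has positive genus. By a theorem of Bell \cite{Be}, if $R$ is a finitely generated non-PI domain over $k$ of GK dimension less than $3$, then its quotient division ring is finite-dimensional on each side over every noncommutative division subalgebra. So $Q(Y)$ has a finite right basis $e_1=1,e_2,\dots,e_m$ over $\phi(Q(X))$. As $y$ runs over a finite set of generators of $\cD(Y)$, we obtain relations
\begin{equation}\label{eq: rel}
ye_i\,\phi(c)=\sum_je_j\,\phi(c_{ij}^y),\qquad 0\ne c\in\cD(X),\quad c^y_{ij}\in\cD(X).
\end{equation}

Choose a finitely generated subring $S\subseteq k$ over which all these data are defined. After enlarging $S$, we may assume that the curves and their completions have smooth geometrically connected fibres. We may also assume that $c$ and the finitely many denominators involved remain nonzero under every homomorphism from $S$ to a field $\kappa=\overline{\mathbb F}_p$. Specializing as in the preceding proof, we obtain a homomorphism
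$$\bar\phi:\cO(X_\kappa)[\partial]\to Q(Y_\kappa),$$
where $Q(Y_\kappa)$ is the quotient division ring of $\cO(Y_\kappa)[\partial]$.

The source of $\bar\phi$ is an Azumaya algebra of degree $p$ over the coordinate ring of $T^*X_\kappa^{(1)}$, where $(1)$ denotes the Frobenius twist \cite{BMR}. By Tsen's theorem, none of its proper quotients is a domain. So $\bar\phi$ is injective. By \eqref{eq: rel}, the right span of the reduced $e_i$ over $\bar\phi(Q(X_\kappa))$ is stable under left multiplication by $\cO(Y_\kappa)[\partial]$. It is finite-dimensional and contains $1$, so it is all of $Q(Y_\kappa)$.

Both division rings have degree $p$. Hence $\bar\phi$ maps centre into centre, and we get a dominant rational map $T^*Y_\kappa^{(1)}\dashrightarrow T^*X_\kappa^{(1)}$ of degree at most $m$. Since $X_\kappa$ has positive genus, this map sends fibres to fibres. After undoing the twist, it induces a nonconstant morphism $\bar Y_\kappa\to\bar X_\kappa$ of degree at most $m$. The scheme of such morphisms is of finite type over $S$, and we have shown that its image contains every closed point of $\operatorname{Spec}S$. By Chevalley's theorem the image contains the generic point. So there is a nonconstant morphism $\bar Y\to\bar X$ over $k$.
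\end{proof}

\section{Concluding remarks and questions}

We first return to locally nilpotent derivations. Let $R$ be a finitely generated non-PI domain of GK dimension less than $3$ with a nonzero locally nilpotent derivation. The construction in \cite{BS} embeds $R$ birationally in some $k(X)[\partial]$, in such a way that the kernel of the derivation consists of the operators of order $0$. Two such derivations give an isomorphism of the kind studied here. If $X$ is rational, Theorem \ref{thm: main1} describes all the ways in which the two can be related. If $X$ has positive genus, Theorem \ref{thm: main2} shows that the two coefficient fields are conjugate. Since order is invariant under conjugation, the two derivations then have the same kernel, and this kernel is the Makar-Limanov invariant of $R$.

Surjectivity of $\phi$ is essential in Proposition \ref{prop: orth}. For example, $x\mapsto x^{-1}\partial$, $\partial\mapsto-x^2/2$ defines an endomorphism of $D_1$ that is not onto. It corresponds to the family of rank one connections $e^{\lambda x^2/2}$, and for this family the left side of the inequality is $3$ while the right side is $2$. Thus our method does not describe the division subalgebras of $D_1$, and it does not address whether Artin's list is complete.

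\begin{quest}
Is every noncommutative division subalgebra of $D_1$ isomorphic to $D_1$?
\end{quest}

Each generator in Theorem \ref{thm: main1} has an evident commutative counterpart, which is a birational transformation of the plane preserving $dx\wedge dy$. The correspondence cannot be injective on outer classes, because $\tau_{1/x}$ is inner.

\begin{quest}
What are the relations among these generators in $\operatorname{Out}(D_1)$? Is $\operatorname{Out}(D_1)$ a quotient of the group of birational transformations of the plane that preserve $dx\wedge dy$?
\end{quest}

Finally, the proof of Lemma \ref{lem: hol} uses little beyond dimension theory. The main ingredient specific to differential operators is the compactly supported direct image in Proposition \ref{prop: orth}.

\begin{quest}
Is there an analogue of Proposition \ref{prop: orth} for $q$-difference and elliptic difference operators? If so, does it give generators for the automorphism groups of the remaining non-PI division rings on Artin's list?
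\end{quest}

\end{document}
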